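# Irreducibility of the higher Painlevé equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every member of the first and second Painlevé hierarchies, and every Noumi–Yamada system of type $A_{2n}^{(1)}$, is irreducible for all values of its parameters. For algebraically independent parameters these equations are strongly minimal. The proof uses Tahara's idea of augmenting the phase space by its Laurent solutions.

## 1. Introduction

Define the Lenard polynomials by $L_0=1$ and $L_{j+1}'=\frac14L_j'''-uL_j'-\frac12u'L_j$, with no constant terms for $j\ge0$. Fix $n\ge1$ and put $c_0=1$. We study three equations of order $2n$:

$$\sum_{k=0}^{n}c_kL_{n+1-k}[u]+\frac t2=0,\tag{I}$$

$$\Big(\frac d{dt}-2v\Big)\Big(\sum_{k=0}^{n-1}c_kL_{n-k}[v'+v^2]+\frac t2\Big)+2\nu=0,\tag{II}$$

$$f_i'=f_i\sum_{k=1}^{2n}(-1)^{k-1}f_{i+k}+\alpha_i\quad(i\in\mathbb Z/(2n+1)),\qquad \sum f_i=t,\quad\sum\alpha_i=1.\tag{IV}$$

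These are the $n$th members of the first and second Painlevé hierarchies and the Noumi–Yamada system of type $A_{2n}^{(1)}$ [NY]. Their *parameters* are $(c_1,\dots,c_n)$, $(c_1,\dots,c_{n-1},\nu)$ and $(\alpha_1,\dots,\alpha_{2n})$. The irreducibility problem asks whether they define new functions, which cannot be obtained from linear equations, abelian functions and equations of lower order.

**Known results.** For $n=1$ the equations are $P_{\rm I}$, $P_{\rm II}$ and $P_{\rm IV}$. Their irreducibility was proved by Nishioka, Umemura, Noumi–Okamoto and Umemura–Watanabe [Ni, Um, NO, UW]. Nagloo and Pillay [NP] recognised these results as strong minimality.

For $n\ge2$, Joshi and Mazzocco [JM] stated the irreducibility of the second hierarchy and gave evidence for it. The theorems I know of are weaker. Shimomura [Sh] proved that solutions of the first hierarchy are transcendental. Gómez-Ullate, Grandati and Milson [GGM] classified the rational solutions of (IV). Christov–Georgiev [CG] and Stoyanova [St] proved Liouville non-integrability of certain higher Painlevé equations at special parameters. None of these results excludes a reduction to lower order.

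**New results.** Let $f$ be a solution of (I), (II) or (IV) in a differential extension of $\mathbb C(t)$. Write $K\langle f\rangle$ for the differential field it generates over $K$. Call $f$ *generic* if $\mathbb C(t)\langle f\rangle$ has transcendence degree $2n$ over $\mathbb C(t)$.

**Theorem A.** *Let $n$ and the parameters be arbitrary, and let $f$ be generic. For every differential field $K\supset\mathbb C(t)$,*
$$\operatorname{trdeg}_KK\langle f\rangle\in\{0,2n\},$$
*and every constant of $K\langle f\rangle$ is algebraic over $K$.*

In particular there is no rational first integral, so the solution through a very general initial point is generic [Bo].

**Theorem B.** *If the parameters are algebraically independent over $\mathbb Q$, then every solution is generic. Hence the equation is strongly minimal.*

**Corollary.** *Let $\mathbb C(t)=K_0\subset\dots\subset K_m$ be a tower of differential fields. Suppose each step either has transcendence degree less than $2n$ or is strongly normal (for example, Picard–Vessiot). Then $K_m$ contains no generic solution. For algebraically independent parameters it contains no solution at all.*

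We do not determine the exact set of parameters for which non-generic solutions exist.

**Method.** Extending Okamoto's construction, Tahara [Ta] added the families of Laurent solutions of the $A_4^{(1)}$ system to its phase space. This gives a manifold on which the flow is regular. We build such a manifold in every rank, together with its autonomous limit, where the level sets become compact. The pole divisor is positive on these level sets, and it appears in the cohomology class of the symplectic form. This forces invariant subvarieties to be large and leads to Theorem B. Theorem A combines a pole count along the same divisor with a form of Umemura's leading-term method.

## 2. A common form

Let $U,V,W,G$ be polynomials in $\lambda$ of the form
$$U=\lambda^n+U_1\lambda^{n-1}+\dots+U_n,\qquad \deg V<n,\qquad W=\lambda^{n+1}+W_0\lambda^n+\cdots,$$
$$G=t\lambda^n+G_1\lambda^{n-1}+\dots+G_n.$$
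Introduce constants $a=(a_1,\dots,a_r)$ and $\delta$, and the following data.

| Case | $\Pi$ | $\Phi(\lambda,G)$ | $r$ | $w$ |
|---|---|---|---|---|
| I | $\lambda^{2n+1}+\sum_{k=1}^{n}a_k\lambda^{2n+1-k}$ | $G$ | $n$ | $2n+3$ |
| II | $\lambda^{2n+1}+\sum_{k=1}^{n-1}a_k\lambda^{2n+1-k}+a_n$ | $\lambda G$ | $n$ | $2n+1$ |
| IV | $\lambda^{2n+1}+\sum_{k=1}^{2n+1}a_k\lambda^{2n+1-k}$ | $G^2/4$ | $2n+1$ | $2$ |

Put $F=\Pi+\Phi$ and $P=\partial\Phi/\partial G$. Let $X$ be the variety of all $(U,V,W,G,a,\delta)$ with
$$V^2+UW=F.$$
It is an affine space of dimension $r+2+2n$. Its coordinates are $U,V,W,\delta$, together with $G$ in case IV. Put $u=W_0-U_1=F_1-2U_1$, where $F_1\in\mathbb C[a,t]$ is the coefficient of $\lambda^{2n}$ in $F$.

Define a vector field $D$ on $X$, with time variable $s$, by
$$U'=2V,\quad V'=(\lambda+u)U-W,\quad W'=-2(\lambda+u)V+\delta P,\quad G'=\delta U.\tag{1}$$
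Thus $t'=\delta$. Eliminating $V$ and $W$ gives
$$2(\lambda+u)U'+u'U-\tfrac12U'''=\delta P.\tag{2}$$

Give $\lambda,U,V,W,G,\delta$ the weights $2,\ 2n,\ 2n+1,\ 2n+2,\ 2n+w-1,\ w$. All coordinates then have positive weight, and $D$ has weight one. Put $\|x\|=\max|x_j|^{1/\operatorname{wt}x_j}$. A *cone* is a closed subvariety stable under the weighted scaling. We write
$$X_0=\{\delta=0\},\qquad\sigma=(a,t,\delta),\qquad\pi=(a,G):X\to\mathcal B=\mathbb C^{r+1+n}.$$

**Lemma 1.** *After a translation of $t$, a solution $f$ of (I), (II) or (IV) gives a solution $x$ of (1) with $\delta=1$ and coordinates in $\mathbb C(t)\langle f\rangle$. If $f$ is generic, it is rational in $x$. If the parameters are algebraically independent, the $a_k$ can be taken algebraically independent.*

*Proof.* In case I put $U_j=\sum_{k\le j}c_kL_{j-k}[u]$. Then (2) holds. The $a_k$ are the corresponding coefficients of $\lambda(\sum c_k\lambda^{n-k})^2$.

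In case II put $u=v'+v^2$ and define $U_j$ in the same way for $j<n$. Let $U_n$ be the second bracket in (II). Then (2) holds, because
$$\partial^3-4u\partial-2u'=(\partial+2v)\partial(\partial-2v).$$
Here $a_1,\dots,a_{n-1}$ are as before, $a_n=\nu^2$, and $vU_n=V(0)+\nu$. For generic $v$ we have $U_n\ne0$.

In case IV we use the dressing chain [VS]. Write $f_i=v_i+v_{i+1}$. Choose $\lambda_0$ transcendental over $\mathbb Q(\alpha)$, and put $\lambda_{i+1}=\lambda_i-\alpha_i$ and $u_i=v_i^2-v_i'-\lambda_i$. Set
$$T_i=\begin{pmatrix}v_i&1\\ \lambda-\lambda_i+v_i^2&v_i\end{pmatrix},\qquad A_i=\begin{pmatrix}0&1\\ \lambda+u_i&0\end{pmatrix}.$$
Then (IV) says that $T_i'=A_{i+1}T_i-T_iA_i$, and $u_{2n+1}=u_0+1$. Hence
$$T_{2n}\cdots T_0=\begin{pmatrix}G/2-V&U\\ W&G/2+V\end{pmatrix}$$
solves (1), with $u=u_0+\frac12$ and $\Pi=\prod_{i=0}^{2n}(\lambda-\lambda_i)$.

The upper right entry of $T_{2n}\cdots T_i$ has top-degree part $f_i\cdots f_{2n-1}$ in the variables $v_j$. So for generic $f$ this matrix is nonzero at $\lambda=\lambda_i$, where its kernel is spanned by $(1,-v_i)^{\mathsf T}$. This recovers $v_0,v_1,\dots$ in turn. ∎

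Let $\gamma_i$ be the roots of $U$ and put $y_i=V(\gamma_i)$. Then $y_i^2=F(\gamma_i)$. At simple roots,
$$\gamma_i'=-2y_i/U_\lambda(\gamma_i).\tag{3}$$

On $X_0$ the map $\pi$ is conserved, and (1) is Mumford's form of the stationary KdV equations. We use three classical facts about it.

**(M1)** [Mu] If $F$ is squarefree, the divisor $\sum(\gamma_i,y_i)-n\infty$ identifies the fibre of $\pi|_{X_0}$ with $J\setminus\Theta_J$. Here $J$ is the Jacobian of $y^2=F$ and $\Theta_J$ is its theta divisor. The $U_k$ have at most double poles on $\Theta_J$. The flow is the translation-invariant field $\mathbf u$ whose pairing with $p(\lambda)d\lambda/y$ is $-2$ times the coefficient of $\lambda^{n-1}$ in $p$.

**(M2)** [SW] Every solution in $X_0$ is meromorphic on $\mathbb C$.

**(M3)** [EK, SW] If $F=(\lambda-c)Q^2$ with $Q$ monic, then $u=-c-2(\log\tau)''$ for an exponential polynomial $\tau$. Consequently the solution tends to the equilibrium $(U,V,W)=(Q,0,(\lambda-c)Q)$ along a general ray.

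## 3. The augmented phase space

### The chart at a pole

Following Tahara, we choose coordinates in which a family of Laurent solutions becomes holomorphic. Put
$$\gamma_1=z^{-2},\qquad\tilde U=\prod_{i\ge2}(\lambda-\gamma_i),\qquad G=\hat G+\delta\tilde U/z.\tag{4}$$
Use $(z,\gamma_2,\dots,\gamma_n,\hat G,a,\delta)$ as coordinates near $z=0$, where $\gamma_2,\dots,\gamma_n$ are distinct and $y_2,\dots,y_n$ are nonzero.

For $i\ge2$ we have $G(\gamma_i)=\hat G(\gamma_i)$, so $y_i$ is holomorphic. Fix the sign of $z$ by $y_1=z^{-2n-1}(1+O(z^2))$. Then (3) gives
$$z'=1+O(z^2),\qquad\gamma_i'=O(z^2)\quad(i\ge2),\qquad\hat G'=\delta\Big(\lambda\tilde U+\frac{z'-1}{z^2}\tilde U-\frac{\tilde U'}z\Big).$$
So $D$ is holomorphic in this chart and transversal to $z=0$.

Call the resulting poles *principal*. At a principal pole $s_0$ we have $u=2(s-s_0)^{-2}+O(1)$, and every coordinate has a pole of order at most four. By (M1), almost every solution in $X_0$ has only principal poles, since the remaining points of $\Theta_J$ have codimension at least two in $J$.

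Call a solution $x$ *tame* on a domain if $u=-2(\log\tau)''$ there, with $\tau$ and $\tau^4x$ holomorphic. Its poles are then exactly the zeros of $\tau$.

**Lemma 2.** *Given $x^0\in X_0$ and $R>0$, all solutions with initial value in some neighbourhood of $x^0$ in $X$ are tame on $|s|<R$.*

*Proof.* By (M2), we may enlarge $R$ so that $x^0(s)$ has no pole on $|s|=R$. Normalise $\tau(0)=1$ and $\tau'(0)=0$. Continue $\tau$ and $\tau^4x$ along a pole-free path to this circle and then once around it. This is possible for initial values in a connected neighbourhood of $x^0$. The Cauchy integrals over the circle are holomorphic in $s$ and in the initial value.

The neighbourhood contains an autonomous solution with only principal poles. By (4), all solutions close to that one are tame on the closed disc. For these, the Cauchy integrals agree with the germs of $\tau$ and $\tau^4x$ at $0$. By the identity theorem they agree throughout the neighbourhood. ∎

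**Lemma 3.** *There is a constant $M$ with the following property. If $\delta=0$ and $\|\pi(x)\|\le1$, then every disc of radius $\frac12$ contains a point where $\|x(s)\|<M$.*

*Proof.* By (M3), autonomous solutions with $\pi=0$ tend to $0$ along a ray. Compactness and homogeneity therefore give constants $\ell$ and $M>8\ell$ such that, whenever $\|\pi(x)\|\le1$ and $\|x(s)\|=\rho\ge M$, there is a point $s'$ with
$$|s'-s|\le\ell/\rho,\qquad \|x(s')\|<\rho/2.$$
Start at a regular point near the centre of the disc and iterate. The norm falls below $M$ after a total displacement of at most $2\ell/M<\frac14$. ∎

The next statement is the Painlevé property, which is usually deduced from isomonodromy [Mi]. We prove the form that we need.

**Lemma 4.** *Every solution of (1) is tame on $\mathbb C$.*

*Proof.* Suppose that $\|x(0)\|\le M$, that $\|\pi(x(0))\|\le1$, and that $\delta$ is small. By Lemma 2 and compactness, $x$ is tame on $|s|<3$. By Lemma 3 and compactness, every disc of radius $\frac34$ centred in $|s|\le2$ contains a point where $\|x\|\le M$ and $\|\pi(x)\|\le1+O(|\delta|)$.

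Now fix any solution and any ray from $0$. Rescaling by a large $\rho$ replaces $\delta$ by $\delta\rho^{-w}=O(\rho^{-2})$. Apply the preceding paragraph repeatedly, with $\rho_0$ large and $\rho_{k+1}=\rho_k+C/\rho_k$ for a suitable constant $C$. Step $k$ advances by $1/\rho_k$ along the ray. It ends within $1/\rho_{k+1}$ of the new position, at a point where $\|x\|\le M\rho_{k+1}$ and $\|\pi(x)\|\le\rho_{k+1}$.

Since $\sum1/\rho_k=\infty$, the functions $\tau$ and $\tau^4x$ continue along the whole of every ray. So they are entire. ∎

Let $\mathbb E$ be the set of all meromorphic solutions of (1). For each $s$, evaluation at $s$ identifies the solutions regular at $s$ with $X$. These charts make $\mathbb E$ a complex manifold. It is Hausdorff because any two solutions have a common regular point. The flow acts on $\mathbb E$ by translation of $s$.

We identify $X$ with the chart at $s=0$, so that
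$$\mathbb E=X\sqcup\Theta.$$
Here $\Theta$ consists of the solutions with a pole at $0$. By Cauchy's formula, $\tau$ normalised at a regular point depends holomorphically on the solution. Thus $\Theta$ is a hypersurface, locally defined by $\tau(0)=0$. Let $\theta\in H^2(\mathbb E,\mathbb Q)$ be its class. The map $\sigma$ is holomorphic on $\mathbb E$, and $\pi$ is holomorphic on $\mathbb E_0=\{\delta=0\}$.

**Proposition 5.**

1. *The map $\pi:\mathbb E_0\to\mathcal B$ is proper.*
2. *If $\Xi\subset\mathbb E$ is a compact irreducible analytic set of dimension $e$, then $\theta^e\cdot\Xi>0$.*
3. *Every irreducible component of $\Theta$ contains a principal pole.*

*Proof.* (1) By Lemma 3, the preimage of $\{\|\pi\|\le1\}$ lies in the image of a compact subset of $X_0$ under the flow for $|s|\le\frac12$. Now rescale.

(2) Use induction on $e$. Some translate of $\Theta$ under the flow does not contain $\Xi$, and this translate has class $\theta$. If $e>0$, it meets $\Xi$, because its complement is an affine space.

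(3) Since $u$ has at most double poles, (1) and (2) show inductively that a coordinate of weight $m$ has poles of order at most $m$. So the rescaled solutions $\epsilon\cdot x(\epsilon s)$ converge as $\epsilon\to0$, in the chart at $s=1$, to a point of $\mathbb E_0$.

Each component of $\Theta$ is closed and stable under scaling. It therefore meets $\mathbb E_0$, necessarily in a hypersurface of $\mathbb E_0$. No trajectory lies in $\Theta$, so the trajectories through this hypersurface fill a set of positive measure. One of them has only principal poles. ∎

## 4. A dimension inequality

Let $E_\sigma$ be a fibre of $\sigma:\mathbb E\to\mathbb C^{r+2}$. "Almost all" refers to Lebesgue measure. For almost all $\sigma$, both $E_\sigma$ and the surface $y^2=\Pi(\lambda)+\Phi(\lambda,g)$ are smooth. The form $dg\wedge d\lambda/2y$ is regular on this surface. With $g_i=G(\gamma_i)$, its trace
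$$\omega=\sum_i\frac{dg_i\wedge d\gamma_i}{2y_i}$$
is a closed regular form on $E_\sigma\cap X$. This is the usual symplectic form in spectral coordinates; compare [Tk].

**Proposition 6.** *For almost all $\sigma$, the form $\omega$ extends holomorphically to $E_\sigma$, and*
$$[\omega]=2\pi i(\delta\theta+\chi)\quad\text{with}\quad\chi\in H^2\big(E_\sigma,\overline{\mathbb Q(a)}\big).$$

*Proof.* Let $t$ vary, keeping $a$ and $\delta\ne0$ fixed. From (3) and $G'=\delta U$ we get
$$\iota_D\omega=\sum_i\frac{(dG)(\gamma_i)}{U_\lambda(\gamma_i)}=dG_1-U_1dt.$$
So $\iota_D$ annihilates the closed form $\omega+\delta^{-1}dG_1\wedge dt$. The flow therefore preserves the forms $\omega$ on the fibres, and they glue over the charts of $E_\sigma$.

We have $\omega=d\vartheta$, where in the three cases
$$\vartheta=\sum y_i\,d\gamma_i,\qquad\sum y_i\frac{d\gamma_i}{\gamma_i},\qquad-\sum\gamma_i\,d\log(y_i+g_i/2).$$
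Stokes' theorem, applied to 2-cycles transversal to the polar divisor of $\vartheta$, gives
$$[\omega]=-2\pi i\sum_H\operatorname{res}_H(\vartheta)\,[H].$$
Here $H$ runs over the polar components, and the residue is computed on a small transversal holomorphic disc.

In case I, $\vartheta$ has no poles in $X$. In case II its residues in $X$ are rational multiples of $\sqrt{a_n}$. In case IV they are rational combinations of roots of $\Pi$, since $(y+g/2)(y-g/2)=\Pi$. All these residues lie in $\overline{\mathbb Q(a)}$.

At a general principal pole only the term $i=1$ contributes. By (4),
$$\begin{aligned}
\text{I:}&\quad y_1=(\text{odd in }z)+\tfrac\delta2z^2+O(z^3),\\
\text{II:}&\quad y_1=(\text{odd in }z)+\tfrac\delta2+O(z),\\
\text{IV:}&\quad\log(y_1+g_1/2)=-(2n+1)\log z+\tfrac t2z+\tfrac{\delta+a_1}2z^2+O(z^3).
\end{aligned}$$
The residues are $-\delta$, $-\delta$ and $-\delta-a_1$.

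On each component of $\Theta$, the residue is holomorphic outside a proper analytic subset. By Proposition 5(3), these values therefore hold on every component. For almost all $\sigma$, they then hold on every component of $\Theta\cap E_\sigma$, and this intersection is generically transversal. ∎

Call an irreducible $D$-invariant cone $Y\subset X$ *admissible* if $\sigma|_Y$ is dominant and $\sigma|_{\operatorname{Sing}Y}$ is not. Write $\dim Y=r+2+d$. The set $Y_0=Y\cap X_0$ contains the origin, so it is nonempty and has pure dimension $r+1+d$. Put
$$\beta=\dim\pi(Y_0),\qquad e=r+1+d-\beta.$$

**Proposition 7.** *If $Y$ is admissible, then $2e\le d$.*

*Proof.* Suppose $2e>d$. Let $\bar Y\subset\mathbb E$ be the closed analytic set of solutions lying in $Y$.

*Step 1: vanishing on general fibres.* For almost all $\sigma$, the fibre $\bar Y_\sigma$ is a manifold of dimension $d$, and $\delta$ is transcendental over $\mathbb Q(a)$. The holomorphic form $\omega^e$ vanishes on $\bar Y_\sigma$. Evaluate $(\delta\theta+\chi)^e$ on an integral homology class and take the coefficient of $\delta^e$. This gives
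$$\theta^e|_{\bar Y_\sigma}=0.\tag{5}$$
We shall contradict (5) by moving a compact fibre at $\delta=0$ into such manifolds.

*Step 2: coordinates on the base.* Let $\mathcal Y$ be the normalisation of $\bar Y$, and let $\mathcal Y_0$ be its locus $\delta=0$. The flow lifts to $\mathcal Y$. It preserves each irreducible component of $\mathcal Y_0$ and of each fibre of $\pi|_{\mathcal Y_0}$. So all these components meet the part lying over $X$.

The map $\pi|_{\mathcal Y_0}$ is proper. By Stein factorisation, we can choose a small ball $B$ in the smooth $\beta$-dimensional part of its image, and a connected component $N_0$ of the preimage of $B$, such that $N_0\to B$ has connected fibres of pure dimension $e$. For a general such ball, holomorphic functions on $N_0$ descend to $B$.

Let $\phi$ be a nonzero polynomial in $\sigma$. Let $k/l$ be the minimum of $\operatorname{ord}\phi/\operatorname{ord}\delta$ over the irreducible components of $N_0$. By normality, $\phi^l/\delta^k$ is holomorphic near $N_0$. It descends to a nonzero function on $B$. After shrinking $B$, it is therefore a unit near $N_0$.

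One component of $N_0$ defines a divisorial valuation of $\mathbb C(Y)$, whose residue field has transcendence degree $r+1+d$. Since $\mathbb C(Y)/\mathbb C(\sigma)$ has transcendence degree $d$, the residue field of $\mathbb C(\sigma)$ has transcendence degree at least $r+1$. Choose $b_1,\dots,b_{r+1}\in\mathbb C(\sigma)$ of order zero with algebraically independent residues. Then $(b_1,\dots,b_{r+1},\delta)$ is a generically finite function of $\sigma$.

Apply the observation about $\phi$ to the numerators and denominators of the $b_j$. The $b_j$ become holomorphic near $N_0$, and their denominators vanish there only when $\delta=0$. They descend to functions on $B$ with generically independent differentials. Complete them to local coordinates $b_1,\dots,b_\beta$ at a general point of $B$, using coordinates of $\mathcal B$. Let $\Xi\subset N_0$ be the fibre over this point.

*Step 3: moving the fibre.* Extend $b_{r+2},\dots,b_\beta$ continuously from $N_0$ to a neighbourhood of $\Xi$ in $\mathcal Y$. Put $\psi=(b_1,\dots,b_\beta,\delta)$. Near $\Xi$, the fibre of $\psi$ through $\Xi$ is $\Xi$ itself. Hence $\psi$ restricts to a proper map from a neighbourhood $N$ of $\Xi$ to a small ball in $\mathbb C^{\beta+1}$.

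Let $o$ be the compactly supported orientation class of this ball, and consider
$$I=\langle\theta^e\cup\psi^*o,[N]\rangle.$$
First support $o$ at $\psi(\Xi)$. This gives $I=\sum m_j\,\theta^e\cdot\Xi_j$, where the $\Xi_j$ are the components of $\Xi$ and $m_j$ is the local degree of $\psi$ on a transversal slice.

We may compute $m_j$ at a point lying over $X$. There the $b_k$ also have holomorphic extensions. The linear homotopy between the two extensions does not change the central fibre. So $m_j$ is a holomorphic intersection multiplicity and is positive. By Proposition 5(2), $I>0$.

Now support $o$ at a general point of the ball. The corresponding fibre of $\psi$ is compact and lies over finitely many values of $\sigma$, all satisfying (5). So $\theta^e$ vanishes on a neighbourhood of that fibre, and $I=0$. This is a contradiction. ∎

## 5. Resonant curves and equilibria

Let $R$ be monic and squarefree of degree $2h+1\ge3$. Call $R$ *resonant* if the vector $\mathbf u$ on the Jacobian of $y^2=R$ is tangent to a proper abelian subvariety.

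**Lemma 8.** *An algebraic family of resonant polynomials has dimension at most $h+1$.*

*Proof.* By Baire's theorem, over some open ball in the family there is a constant nonzero sub-Hodge structure $H\subset H^1$ whose holomorphic forms annihilate $\mathbf u$. Let $\dim H=2m$. The space
$$S_1=\{p:\ p\,d\lambda/y\in H^{1,0}\}$$
has dimension $m$, and its elements have degree at most $h-2$.

Let $S_2$ consist of the polynomials $q$ of degree at most $h$ for which the class of $q\,d\lambda/y$ is orthogonal to $H$. Such a form has at most a double pole at infinity, and forms in $H^{1,0}$ have a double zero there. So orthogonality to $H^{1,0}$ is automatic, and $\dim S_2\ge h+1-m$.

Let $e_k$ be the roots of $R$, and let $(\dot e_k)$ be tangent to the family. Differentiate a local section $p\,d\lambda/y$ of $H^{1,0}$. The result
$$\Big(\dot p+\frac p2\sum_k\frac{\dot e_k}{\lambda-e_k}\Big)\frac{d\lambda}y$$
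has its class in $H$. Pair it with $q\,d\lambda/y$, where $q\in S_2$, using the residue formula for the cup product. Infinity contributes nothing, and we obtain
$$\sum_k\frac{p(e_k)q(e_k)}{R_\lambda(e_k)}\,\dot e_k=0.$$

Comparing degrees shows that the products $pq$ span a space of dimension at least $\dim S_1+\dim S_2-1\ge h$. They have degree less than $2h+1$. So they impose at least $h$ independent conditions on $\dot e\in\mathbb C^{2h+1}$. ∎

Let $\mathcal B_h\subset\mathcal B$ be the set where $F=Q^2R$, with $Q,R$ monic and $\deg R=2h+1$. It is closed and irreducible of dimension $r+1+h$, and it contains $\mathcal B_0$. The points with a given $R$ form a set of dimension $r-h$.

**Lemma 9.** *Let $F=Q^2R$, with $R$ squarefree and not resonant. Then every autonomous trajectory over $F$ has Zariski closure of dimension at least $h$.*

*Proof.* A constant root of $U$ is also a root of $V$ and $W$, hence of $Q$. Divide out such roots. The remaining roots are simple, since a multiple root of $U$ is a root of $F$ and is therefore constant.

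For $\deg p<h$, equation (3) gives
$$\sum_i\frac{p(\gamma_i)\gamma_i'}{y_i/Q(\gamma_i)}=-2\sum_i\frac{(pQ)(\gamma_i)}{U_\lambda(\gamma_i)}.$$
The right side is $-2$ times the coefficient of $\lambda^{h-1}$ in $p$. So the Abel image of the divisor $\sum(\gamma_i,y_i/Q(\gamma_i))$ on $y^2=R$ moves with velocity $\mathbf u$. It is therefore Zariski dense in the Jacobian. ∎

The equilibria in $X_0$ form the irreducible variety
$$Z=\{U=Q,\ V=0,\ W=(\lambda-c)Q\}$$
of dimension $r+1$. Its coordinates are $c$ and the coefficients of $Q$, together with those of $G$ in case IV. The map $\pi:Z\to\mathcal B_0$ is bijective.

**Lemma 10.** *The map $(a,t):Z\to\mathbb C^{r+1}$ is generically finite. The field $\mathbb C(Z)$ does not embed in $\overline{\mathbb C(a)}(t)$ over $\mathbb C(a,t)$.*

*Proof.* In cases I and II, expand
$$\lambda^{-n}Q=(F/\lambda^{2n+1})^{1/2}(1-c/\lambda)^{-1/2}.$$
In case I this gives $\mathbb C(Z)=\mathbb C(a,c)$, and the coefficient of $\lambda^{-n-1}$ expresses $t$ as a polynomial of degree $n+1$ in $c$.

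In case II, $Q(0)-t/2$ is a polynomial of degree $n$ in $c$, and $c=-a_n/Q(0)^2$. So $\mathbb C(Z)=\mathbb C(a,Q(0))$, and $t$ has degree $2n+1$ as a rational function of $Q(0)$. In both cases the degree exceeds one, which proves the claims.

In case IV put $\lambda=c+x^2$, so that $\Pi=(xQ+G/2)(xQ-G/2)$. Then $xQ+G/2=\prod(x+x_j)$, where $x_j^2=\lambda_j-c$ and the $\lambda_j$ are the roots of $\Pi$. Thus $\mathbb C(Z)$ is algebraic over $\mathbb C(a,c)$, and $t=2\sum x_j$ is a nonconstant function of $c$.

Moreover $x_j=\pm G(\lambda_j)/2Q(\lambda_j)$. An embedding would therefore give a rational parametrisation of the elliptic curve $y^2=(\lambda_0-c)(\lambda_1-c)(\lambda_2-c)$, which is impossible. ∎

## 6. Proof of Theorem B

Suppose that some solution is not generic. By Lemma 1, we obtain a nonempty invariant subvariety of dimension at most $2n$, on which $\delta=1$ and $a$ is a fixed algebraically independent tuple. Specialising its remaining coefficients, we may assume that it is defined over $\overline{\mathbb Q(a)}$.

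Spread it out over $a$-space and take the closure of its orbit under scaling. This gives a proper invariant cone on which $\sigma$ is dominant. Choose an irreducible such cone $Y$ of least dimension. Its singular locus is an invariant cone, so $Y$ is admissible. In the notation of §4, $d<2n$.

Let $C$ be a component of $Y_0$ with $\dim\pi(C)=\beta$. It is invariant, and the general fibre of $\pi|_C$ has dimension $e$. By Proposition 5(1), $\pi(C)$ is closed.

**Step 1: $d>0$.** If $d=0$, then $e=0$ by Proposition 7. So $D$ vanishes on $C$, and $C=Z$.

The general solutions in $Y$ are algebraic and, by Lemma 4, meromorphic. Hence they are rational in $t$. Thus $\mathbb C(Y)\subset k(t)$ for some finite extension $k$ of $\mathbb C(a,\delta)$.

Take a divisorial valuation of $k(t)$ centred on $C$. Since $Z$ dominates $(a,t)$-space, the residue field of $k$ is algebraic over $\mathbb C(a)$, and the residue of $t$ is transcendental over it. So this is a Gauss valuation, and $\mathbb C(Z)\subset\overline{\mathbb C(a)}(t)$. This contradicts Lemma 10.

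**Step 2: $C$ contains $Z$.** By Proposition 7 and Step 1,
$$\beta\ge r+1+e,\qquad\beta\ge r+2.$$
Let $h$ be least with $\pi(C)\subset\mathcal B_h$. Then $h\ge1$, and $R$ is squarefree at a general point of $\pi(C)$. It varies in a family of dimension at least $\beta-(r-h)\ge h+2$. Lemmas 8 and 9 now give $e\ge h$.

Since also $\beta\le r+1+h$, we conclude that
$$e=h,\qquad d=2h,\qquad\pi(C)=\mathcal B_h.$$
In particular $C$ meets every fibre over $\mathcal B_0$. It is closed and invariant, so (M3) gives $Z\subset C$.

**Step 3: normal form at an equilibrium.** Let $z\in Z$ be very general. Linearise (1) at $z$ and evaluate at the roots $\gamma_j$ of $Q$. The nonzero eigenvalues are $\pm\mu_j$, where
$$\mu_j^2=4(\gamma_j-c).$$
The $\mu_j$ are linearly independent over $\mathbb Q$. The generalised kernel has dimension $r+2$. It contains $T_zZ$, and $d\delta$ is nonzero on it. By Lemma 10, $d\sigma$ is an isomorphism on this generalised kernel.

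By the Poincaré–Dulac theorem, there are formal coordinates $x_1,\dots,x_{r+2},\xi_1,\eta_1,\dots,\xi_n,\eta_n$ at $z$ in which the semisimple part of $D$ is
$$\sum_j\mu_jE_j,\qquad E_j=\xi_j\partial_{\xi_j}-\eta_j\partial_{\eta_j}.$$
By the linear independence of the $\mu_j$, each $E_j$ acts on any finite jet space as a polynomial in $D$ without constant term. Hence the $E_j$ preserve all $D$-invariant ideals. They annihilate $\delta$, and they annihilate $\pi$ modulo $\delta$.

**Step 4: $C$ is smooth at $z$.** Let $\hat C$ be a formal branch of $C$ at $z$, and let $\hat Y$ be a branch of $Y$ containing it. Both are invariant. Let $S$ be the set of $j$ for which $\xi_j$ or $\eta_j$ is nonzero on $\hat C$. The fields $E_j$ with $j\in S$ are generically independent on $\hat C$ and tangent to the fibres of $\pi$. So $|S|\le e=h$.

Let $j\notin S$, and suppose that $\xi_j\ne0$ on $\hat Y$. Take a prime divisor over $\hat C$ in the normalisation of $\hat Y$. Choose positive integers $k,l$ such that $\xi_j^l/\delta^k$ is a unit at this divisor.

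The derivation $E_j$ extends to the normalisation [Se] and preserves the minimal primes of $(\delta)$. It vanishes on $\hat C$. So it vanishes on the residue field of the divisor, which is finite over the function field of $\hat C$. But $E_j$ multiplies the unit $\xi_j^l/\delta^k$ by $l$, a contradiction. The same argument applies to $\eta_j$.

Since $\dim\hat Y=r+2+2h$, it follows that
$$|S|=h,\qquad\hat Y=\{\xi_j=\eta_j=0\text{ for }j\notin S\}.$$
Every such branch contains $\{\xi=\eta=0\}$, on which $\sigma$ is a formal isomorphism. If there were two such branches, $\sigma$ would be dominant on $\operatorname{Sing}Y$. So there is only one. Therefore $C$ has the single branch $\hat Y\cap\{\delta=0\}$, which is smooth.

**Step 5: conclusion.** The linearisation of $D$ acts on $T_zC$ with exactly $2h$ nonzero eigenvalues. Taking its characteristic polynomial at the generic point of $Z$, we obtain a factor of degree $2h$ of
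$$\prod_{j=1}^n\big(\mu^2-4(\gamma_j-c)\big)\in\mathbb C(Z)[\mu].$$
This is the generic monic polynomial of degree $n$ in $\mu^2$, and $\mathbb C(Z)$ is purely transcendental over the field of its coefficients. So it is irreducible. Hence $h=n$ and $d=2n$, a contradiction.

Thus every solution is generic. Strong minimality then follows from Theorem A. ∎

## 7. Proof of Theorem A

The parameters are now arbitrary. Let $K\supset\mathbb C$ be algebraically closed. Take indeterminates $G_1,\dots,G_n$, and put
$$k_0=\overline{K(G_1,\dots,G_n)},\qquad F_0=\lambda^{2n+1}+\Phi(\lambda,G_1\lambda^{n-1}+\dots+G_n).$$
The polynomial $F_0$ is squarefree, as the specialisation $G=1$ shows. It has no $\lambda^{2n}$ term.

Let $J$ be the Jacobian of $y^2=F_0$ over $k_0$, and put $\Omega=\overline{k_0(J)}$. Let $D_0$ be the $k_0$-derivation of $\Omega$ defined by $\mathbf u$.

**Lemma 11.** *The abelian variety $J$ is simple.*

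*Proof.* Assume $n\ge2$ and consider the pencil $G=\lambda+c$. The roots of $F_0$ are as follows.

- In case I, they are the roots of $\lambda^{2n+1}+\lambda=-c$.
- In case II, they are $0$ and the roots of $\lambda^{2n}+\lambda=-c$.
- In case IV, they are the numbers $-x^2$, where $x^2+2x^{2n+1}=c$.

Each polynomial on the left has nondegenerate critical points with distinct critical values. Each singular curve in the pencil has exactly one node. The pairs of roots that collide form a connected graph, because the monodromy of a polynomial is transitive. In case II the root $0$ joins this graph at $c=0$.

Modulo two, $H_1$ is the group of even subsets of the roots, and a vanishing cycle is the corresponding pair. A spanning tree therefore gives $2n$ linearly independent vanishing cycles with connected intersection graph.

An abelian subvariety of $J$ gives a symplectic subspace $H\subset H_1(\mathbb Q)$ that is invariant under a finite-index subgroup of the monodromy. By the Picard–Lefschetz formula, each vanishing cycle lies in $H$ or in $H^\perp$. By connectedness, our $2n$ cycles all lie in the same one. So $H=0$ or $H=H_1(\mathbb Q)$. ∎

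**Lemma 12.** *If $\psi\in\Omega$ and $D_0\psi=b_0+\sum b_kU_k$ with all $b_k\in k_0$, then all $b_k$ vanish and $\psi\in k_0$.*

*Proof.* First let $\psi\in k_0(J)$. Since $J$ is simple, no divisor is invariant under $\mathbf u$. So $D_0$ raises every pole order by one. By (M1), $\psi\in H^0(J,\mathcal O(\Theta_J))=k_0$. The $U_k$ are algebraically independent over $k_0$, so all $b_k$ vanish.

For general $\psi$, taking a trace to $k_0(J)$ shows that all $b_k$ vanish. Then $D_0$ annihilates the coefficients of the minimal polynomial of $\psi$ over $k_0(J)$. So they lie in $k_0$, and hence so does $\psi$. ∎

**Lemma 13.** *Let $\Lambda$ be an algebraically closed $D_0$-stable field with $K\subset\Lambda\subset\Omega$. Then $\Lambda\subset k_0$ or $\Lambda=\Omega$.*

*Proof.* Suppose $\Lambda\not\subset k_0$. By Lemma 12, $D_0$ is nonzero on $\Lambda$. The differential field $\operatorname{Frac}(\Omega\otimes_\Lambda\Omega)$ contains two copies of $\Omega$, algebraically independent over $\Lambda$. They give coefficient tuples $G^{(i)}$, Jacobians $J_i$, and points $x_i\in J_i$ moving with velocities $\mathbf u_i$, for $i=1,2$.

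Put $k_2=\overline{K(G^{(1)},G^{(2)})}$, a field of constants. A nonconstant element of $\Lambda$ is algebraic over both $k_2(x_1)$ and $k_2(x_2)$. So the locus of $(x_1,x_2)$ over $k_2$ is a proper subvariety of $J_1\times J_2$.

This locus is tangent to $(\mathbf u_1,\mathbf u_2)$. Its stabiliser therefore contains a proper abelian subvariety tangent to $(\mathbf u_1,\mathbf u_2)$. By simplicity, both projections of that subvariety are isogenies. Thus the pairs $(J_1,\mathbf u_1)$ and $(J_2,\mathbf u_2)$ are isogenous.

Only countably many polynomials $F_0$ give pairs in one isogeny class. Indeed, there are countably many isogenies and polarisations, and Torelli's theorem determines the curve. After the choice of a Weierstrass point, only a scaling of $\lambda$ remains, and $\mathbf u$ determines it.

Since $K$ is uncountable, $G^{(2)}$ is therefore algebraic over $K(G^{(1)})$. By the independence of the two copies, $G^{(2)}$ lies in $\Lambda$. Hence $k_0\subset\Lambda$.

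Now consider the $\Omega$-span of $d\Lambda$ in the space of differentials of $\Omega/k_0$. It is nonzero and stable under the Lie derivative along $D_0$. The invariant forms of $J$ are a horizontal basis of this space, and the field of constants is $k_0$. So the span is generated by invariant forms.

It thus defines a translation-invariant foliation of $J$ with algebraic leaves of positive codimension. These leaves are cosets of a proper abelian subvariety, so they are points. Hence $\Lambda=\Omega$. ∎

**Proposition 14.** *Let $K\supset\mathbb C(t)$ be an algebraically closed differential field, and let $f$ be a solution with $\operatorname{trdeg}_KK\langle f\rangle=2n$. Then every element of $\overline{K\langle f\rangle}\setminus K$ generates a differential field of transcendence degree $2n$ over $K$.*

*Proof.* Let $L$ be the differential field generated over $K$ by such an element, and let $d>0$ be its transcendence degree. It is finitely generated as a field. Pass to (1) by Lemma 1.

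For fixed $F$, the variety $V^2+UW=F$ has dimension at most $n$. Indeed, a root of $U$ of multiplicity $m$ contributes one parameter to $U$ and at most $m-1$ to $V$. So $G_1,\dots,G_n$ are algebraically independent over $K$. Then $F$ is squarefree, and $V,W$ are algebraic over $K(U,G)$. Thus the $\gamma_i$ and $G_k$ form a transcendence basis.

Adjoin a constant $\epsilon$, and multiply each $\gamma_i$ and $G_k$ by $\epsilon$ raised to its weight. From now on these letters denote the rescaled variables. They satisfy the equations for $F_\epsilon=F_0+O(\epsilon)$, the polynomial obtained by also rescaling $a$ and $t$.

We can therefore embed $\overline{K\langle f\rangle}(\epsilon)$ in the field of Puiseux series in $\epsilon$ over $\Omega$. By (1) and (3),
$$\epsilon\frac d{dt}=D_0+\sum_{j\ge1}\epsilon^jD_j+\epsilon\partial+\epsilon^w\sum_kU_k\frac\partial{\partial G_k}.\tag{6}$$
Here the $D_j$ annihilate $k_0$. The derivation $\partial$ extends that of $K$ and annihilates the $\gamma_i$ and $G_k$. It preserves $k_0$.

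Choose $m$ such that $L_1=L(\epsilon^{1/m})\subset\Omega((\epsilon^{1/m}))$. Let $\Lambda\subset\Omega$ be the algebraic closure of the residue field of $L_1$. It is stable under $D_0$. Passing to residue fields cannot increase relative transcendence degree, so
$$\operatorname{trdeg}_K\Lambda\le d,\qquad\operatorname{trdeg}_\Lambda\Omega\le2n-d.$$
Hence $\operatorname{trdeg}_K\Lambda=d$. By Lemma 13, it suffices to exclude $\Lambda\subset k_0$.

Suppose $\Lambda\subset k_0$. For nonzero $\phi=\sum\phi_j\epsilon^j\in L_1$, put
$$\ell(\phi)=\inf\{j:\phi_j\notin k_0\}-\operatorname{ord}\phi\ \in\ \tfrac1m\mathbb Z_{>0}\cup\{\infty\}.$$
Let $\kappa=\min(w,\min_\phi\ell(\phi))$. If $\kappa<w$, choose $\phi$ of order zero with $\ell(\phi)=\kappa$. If $\kappa=w$, choose $\phi$ of order zero with $\phi_0\notin K$, which is possible because $d>0$.

By (6), the element $\epsilon\,d\phi/dt\in L_1$ has positive order, and its coefficients at exponents below $\kappa$ lie in $k_0$. Modulo $k_0$, its coefficient at exponent $\kappa$ is
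$$D_0\phi_\kappa\quad\text{if }\kappa<w,\qquad\qquad D_0\phi_w+\sum_kU_k\frac{\partial\phi_0}{\partial G_k}\quad\text{if }\kappa=w.$$
By Lemma 12, this coefficient is not in $k_0$ in either case. So $\ell(\epsilon\,d\phi/dt)<\kappa$, a contradiction. ∎

*Proof of Theorem A.* Work in a differentially closed field. Put $k=\overline{\mathbb C(t)}$ and $p=\operatorname{tp}(f/k)$. By Proposition 14, $f$ is algebraic over $k\langle b\rangle$ for every $b\in\overline{k\langle f\rangle}\setminus k$. In particular, $p$ admits no proper fibrations.

The type $p$ is also orthogonal to the constants. Otherwise, for some algebraically closed $K$ independent of $f$ over $k$, the field $\overline{K\langle f\rangle}$ would contain a constant outside $K$. That constant would generate a differential field of transcendence degree $1<2n$, contradicting Proposition 14.

Moosa and Pillay [MP, Proposition 2.3] proved that a stationary type of finite rank with no proper fibrations satisfies one of the following:

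1. It is almost internal to a minimal type that is not locally modular.
2. It is interalgebraic over its base with a tuple of independent realisations of a minimal type over that base.

In differentially closed fields, a minimal type that is not locally modular is nonorthogonal to the constants. This is the Hrushovski–Sokolović theorem; see [PZ]. So the first alternative is excluded.

In the second alternative, Proposition 14 shows that $f$ is interalgebraic with the first member of the tuple. Hence $p$ is minimal, which means that $\operatorname{trdeg}_KK\langle f\rangle\in\{0,2n\}$ for every $K$. The assertion about constants follows from orthogonality. ∎

*Proof of the Corollary.* Suppose that $K_m$ contains a generic solution $f$. Let $i$ be least such that $f$ is algebraic over $K_i$. By Theorem A, $f$ has transcendence degree $2n$ over $K_{i-1}$. So $K_i/K_{i-1}$ must be strongly normal. Such an extension is generated by a tuple whose type is internal to the constants. This contradicts the orthogonality of $p$ to the constants. The last assertion follows from Theorem B. ∎
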